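\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Lb}{\mathrm{Lip}_{\mathrm{bs}}}
\DeclareMathOperator{\Ent}{Ent}
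\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}

\title{The Cheeger--Gromoll theorems on $\RCD(0,\infty)$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a line splits off an $\RCD(0,\infty)$-space.
The splitting theorem is known to fail without a dimension bound,
and its known repairs involve a smooth potential function.
We show that the exponential decay rates of the measure along the two halves of a line
have nonnegative sum, and that the line splits off exactly when this sum is zero.
We also prove the Cheeger--Gromoll structure theorem in this generality:
an $\RCD(0,\infty)$-space with a cobounded, or a proper finite-covolume,
group of measure-preserving isometries is the product of $\R^k$ and a space of finite measure.
In particular, a complete manifold with nonnegative Bakry--\'Emery Ricci curvature
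and finite weighted volume has a finitely generated, virtually abelian fundamental group.
Following the approach of Gigli--Ketterer--Kuwada--Ohta to the spectral gap,
we work with lifts of functions to the Wasserstein space.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sc:intro}

The \emph{Riemannian curvature-dimension condition} $\RCD(K,N)$
expresses, for a metric measure space, that the Ricci curvature is at least $K$
and the dimension is at most $N$.
For $N<\infty$ its structure theory rests on Gigli's \emph{splitting theorem} \cite{Gi2},
which extends those of Cheeger--Gromoll \cite{CG1} and Cheeger--Colding \cite{CC}:
an $\RCD(0,N)$-space containing a line splits off $\R$.
Mondino--Wei \cite{MW} deduced from it the analogue of the Cheeger--Gromoll
\emph{structure theorem} \cite{CG1,CG2}, by which the universal cover of a compact
$\RCD(0,N)$-space is the product of $\R^k$ and a compact space.
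See \cite{CMS} for recent finite-dimensional splitting theorems for group actions.
The aim of this article is to establish both theorems for $N=\infty$.

The literal statement of the splitting theorem is false in this case.
A complete weighted manifold $(M,g,\e^{-f}\mathrm{vol}_g)$ satisfies $\RCD(K,\infty)$
if and only if $\Ric_f:=\Ric+\Hess f\ge K$.
Hyperbolic space with $f=C\,d^2(o,\cdot)$ and large $C$ has $\Ric_f>0$,
contains lines, and does not split.
For manifolds, Lichnerowicz \cite{Lic} recovered the splitting when $f$ is bounded,
and weaker sufficient conditions on $f$ were found later
(see \cite{FLZ,WW,Wy}).
A general $\RCD(0,\infty)$-space has no potential $f$, so these conditions have no meaning there.
To our knowledge it has remained open which lines split off such a space,
and whether the structure theorem holds, even for cocompact actions.

Our answer to the first question is a necessary and sufficient condition.
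Let $(X,d,\fm)$ be an $\RCD(K,\infty)$-space with $K\ge0$.
Define the \emph{decay rate} of a unit speed ray $\gamma$ by
\begin{equation}\label{eq:alpha}
\alpha(\gamma):=\lim_{r\downarrow0}\,\liminf_{T\to\infty}
\frac1T\bigg(-\log\fm\big(B_r(\gamma(T))\big)-\frac{KT^2}{2}\bigg)\in[-\infty,\infty].
\end{equation}
The limit in $r$ exists by monotonicity.
A \emph{line} is an isometric embedding $\gamma:\R\to X$, and we write $\gamma^\pm(t):=\gamma(\pm t)$ for $t \ge 0$.
All products carry the $L^2$-product metric.

\begin{theorem}[Splitting theorem]\label{th:line}
Let $(X,d,\fm)$ be an $\RCD(K,\infty)$-space with $K\ge0$, and let $\gamma$ be a line in $X$.
Then $\alpha(\gamma^\pm)>-\infty$ and
\[ \alpha(\gamma^+)+\alpha(\gamma^-)\ge0. \]
Equality holds if and only if there are an $\RCD(K,\infty)$-space $(Y,d_Y,\fm_Y)$,
a point $y_0\in Y$ and $a\in\R$ such that$:$
\begin{enumerate}[{\rm (i)}]
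\item there is an isometry from $X$ onto $\R\times Y$ sending $\gamma(t)$ to $(t,y_0)$ for all $t;$
\item this isometry sends $\fm$ to $\e^{-Kt^2/2+at}\,dt\times\fm_Y$.
\end{enumerate}
In that case $a=\alpha(\gamma^-)$.
\end{theorem}

Thus, for $K=0$, a line splits off with $a=0$ as soon as the measure of
small balls does not decay exponentially along it.
Volume comparison verifies this hypothesis on $\RCD(0,N)$-spaces,
and on weighted manifolds with bounded $f$ (\cite[Theorem~1.2]{WW}).
So Theorem~\ref{th:line} contains the splittings of Gigli and of Lichnerowicz,
apart from the assertion that the factor has dimension at most $N-1$.

The next two theorems need no assumption on decay rates.

\begin{theorem}[Two ends]\label{th:ends}
Let $(X,d,\fm)$ be an $\RCD(0,\infty)$-space.
Suppose that the complement of some compact set is the disjoint union of two open sets of infinite measure.
Then $X$ is isomorphic to $(\R,|\cdot|,dt)\times Y$ for a compact $\RCD(0,\infty)$-space $Y$.
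\end{theorem}

Let a group $G$ act on $X$ by measure-preserving isometries.
The action is \emph{cobounded} if $G\cdot B=X$ for some bounded set $B$.
It is \emph{proper} if $\{g\in G\,|\,gB\cap B\ne\emptyset\}$ is finite for every bounded set $B$.
A proper action has \emph{finite covolume} if $G\cdot\Omega=X$ for some Borel set $\Omega$ with $\fm(\Omega)<\infty$.

\begin{theorem}[Structure theorem]\label{th:structure}
Let a group $G$ act on an $\RCD(0,\infty)$-space $(X,d,\fm)$ by measure-preserving isometries.
Assume that the action is
\begin{enumerate}[{\rm (a)}]
\item cobounded, or
\item proper with finite covolume.
\end{enumerate}
Then $X$ is isomorphic to $(\R^k,|\cdot|,\cL^k)\times Y$ for some $k\ge0$
and some $\RCD(0,\infty)$-space $Y$ of finite measure, and $G$ acts by product maps.
In case {\rm (a)} the space $Y$ is bounded, and it is compact if the action is cocompact.
In case {\rm (b)} the action on $\R^k$ has finite kernel and crystallographic image,
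so that $G$ contains $\Z^k$ as a subgroup of finite index.
\end{theorem}

Case (b) appears to be new also in the smooth setting.
Applied to the deck group of a universal cover, it gives the following.

\begin{corollary}\label{co:smooth}
Let $(M,g)$ be a connected complete Riemannian manifold and $f\in C^\infty(M)$.
If $\Ric_f\ge0$ and $\int_M\e^{-f}\,d\mathrm{vol}_g<\infty$,
then $\pi_1(M)$ is finitely generated and contains some $\Z^k$ with finite index.
The weighted universal cover is the product of $(\R^k,|\cdot|,\cL^k)$ and a space of finite measure.
\end{corollary}

For compact $M$ this follows from \cite{Lic}.
Wei--Wylie asked, after \cite[Corollary~4.5]{WW}, whether finitely generated fundamental groups
are virtually nilpotent under $\Ric_f\ge0$ with no assumption on $f$.
Corollary~\ref{co:smooth} gives a stronger conclusion when the weighted volume is finite.

Let us recall the classical proof.
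The Laplacian comparison theorem makes the two Busemann functions of a line superharmonic,
the strong maximum principle makes them harmonic, and the Bochner formula shows that their gradients are parallel.
For $N=\infty$ there is no pointwise Laplacian comparison with a decaying right-hand side.
Moreover $\fm$ need not be doubling and $X$ need not be locally compact,
so even the existence of lines in Theorem~\ref{th:structure} is unclear.

Gigli--Ketterer--Kuwada--Ohta \cite{GKKO} met the last two obstacles when they proved that an $\RCD(K,\infty)$-space
with spectral gap $K>0$ splits off a Gaussian line.
Their idea is to study the lift $\mu\mapsto\int_Xu\,d\mu$ of an eigenfunction $u$ to the Wasserstein space,
to get a distance-preserving flow from equality in the Bochner inequality,
and to return to $X$ through Lipschitz functions instead of Lebesgue points.
We apply this idea to Busemann functions.
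The lift of a Busemann function is a limit of renormalized Wasserstein distances to far away measures.
The evolution variational inequality for the heat flow therefore gives a Laplacian comparison
in which the entropy of these measures replaces the dimension (Proposition~\ref{pr:comp}).
The argument does not need a ray, and this is what allows us to treat group actions.

The passage from a function with unit gradient and constant Laplacian to a product (Theorem~\ref{th:func})
is a statement of a known type.
See \cite{Gi2,ABS} for $N<\infty$, and \cite{Ha}, where a line with exponential weight is split off
an $\RCD(0,\infty)$-space in the equality case of an isoperimetric inequality.
We include a short complete proof, which uses the spectral theorem in place of regular Lagrangian flows.

Section~\ref{sc:prel} collects the facts we use.
Section~\ref{sc:horo} proves the Laplacian comparison at infinity, and Section~\ref{sc:flow} constructs the flow.
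Section~\ref{sc:isom} derives the product structure and proves Theorems~\ref{th:line} and \ref{th:ends}.
Section~\ref{sc:final} proves Theorem~\ref{th:structure} and ends with some remarks.

\section{Preliminaries for $\RCD$-spaces}\label{sc:prel}

\subsection{$\CD(K,\infty)$-spaces}

Throughout, $(X,d)$ is a complete, separable, geodesic metric space with a base point $o$.
The Borel measure $\fm$ has full support and is finite on bounded sets, and $K\ge0$.
We write $(\cP^2(X),W_2)$ for the $L^2$-Wasserstein space.
The entropy is $\Ent_\fm(\rho\fm):=\int_X\rho\log\rho\,d\fm$, and is $\infty$ on measures that are not absolutely continuous.

\begin{definition}[Curvature-dimension condition]
$(X,d,\fm)$ satisfies $\CD(K,\infty)$ if any $\mu_0,\mu_1\in\cP^2(X)$ of finite entropy are joined by a $W_2$-geodesic with
\begin{equation}\label{eq:CD}
\Ent_\fm(\mu_s)\le(1-s)\Ent_\fm(\mu_0)+s\Ent_\fm(\mu_1)-\frac K2s(1-s)W_2^2(\mu_0,\mu_1).
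\end{equation}
\end{definition}

If $K>0$, then $\fm$ has Gaussian decay (\cite[Theorem~4.26]{St}), so Lipschitz functions belong to $L^2(X)$.
Every $W_2$-geodesic is induced by a probability measure on geodesics of $X$ (\cite{Lis}).

We denote by $|\nabla\phi|$ the minimal weak upper gradient, by $W^{1,2}(X)$ the Sobolev space,
and by $\Lb(X)$ the space of Lipschitz functions with bounded support.
The weak gradient can be defined either through test plans or by relaxation of slopes of functions in $\Lb(X)$ (\cite{AGS1,AGS2}).
By locality it is defined for every Lipschitz function.

\subsection{$\RCD(K,\infty)$-spaces}

A $\CD(K,\infty)$-space is an \emph{$\RCD(K,\infty)$-space} if $\phi\mapsto\int_X|\nabla\phi|^2\,d\fm$ is a quadratic form.
Then $\cE(\phi,\psi):=\int_X\langle\nabla\phi,\nabla\psi\rangle\,d\fm$ is a strongly local Dirichlet form with generator $\Delta$,
and $\Lb(X)$ is dense in $W^{1,2}(X)$.
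We use the following facts from \cite{AGS3,AGMR}.

The heat flow $(\sH_t)_{t\ge0}$ acts on $\cP^2(X)$ and does not increase $W_2$.
For $t>0$ the measure $\sH_t\mu$ has finite entropy, and
$\sH_t\delta_x=p_t(x,\cdot)\fm$ for a symmetric kernel $p_t$.
For Borel functions $\phi$ that are nonnegative or of at most linear growth we put
$\sH_t\phi(x):=\int_X\phi\,d(\sH_t\delta_x)$.
This pointwise semigroup extends $\e^{t\Delta}$, and it does not increase Lipschitz constants.
With $I_K(t):=\int_0^t\e^{Ks}\,ds$, the \emph{evolution variational inequality} reads
\begin{equation}\label{eq:EVI}
\frac{\e^{Kt}}2W_2^2(\sH_t\mu,\nu)-\frac12W_2^2(\mu,\nu)
\le I_K(t)\big\{\Ent_\fm(\nu)-\Ent_\fm(\sH_t\mu)\big\}
\end{equation}
for $\mu,\nu\in\cP^2(X)$ and $t>0$.
For $\phi\in W^{1,2}(X)$ we have the \emph{gradient estimate}
\begin{equation}\label{eq:BE}
|\nabla\sH_t\phi|^2\le\sH_t(|\nabla\phi|^2)\qquad\fm\text{-a.e.},
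\end{equation}
which is the integrated form of the Bochner inequality.
We also have the \emph{Sobolev-to-Lipschitz property}:
if $|\nabla\phi|\le L$ a.e., then $\phi$ has an $L$-Lipschitz representative.

Finally, Wang's Harnack inequality \cite{Wa} holds on these spaces by \cite{Li}:
for bounded Borel $\phi$ and all $x,y\in X$,
\begin{equation}\label{eq:Har}
\big(\sH_t\phi(x)\big)^2\le\e^{d^2(x,y)/2t}\,\sH_t(\phi^2)(y).
\end{equation}

\begin{lemma}[Properties of the heat flow]\label{lm:heat}
Let $t>0$.
\begin{enumerate}[{\rm (i)}]
\item We have $\|p_t(x,\cdot)-p_t(y,\cdot)\|_{L^1}\le(\e^{d^2(x,y)/2t}-1)^{1/2}$.
Hence $\sH_t\phi$ is continuous for bounded $\phi$,
and a bounded function fixed by all $\sH_t$ is constant.
\item If $\phi\ge0$ and $\sH_t\phi$ vanishes at one point, then $\phi=0$ a.e.
\item The estimate \eqref{eq:BE} and the Sobolev-to-Lipschitz property hold for every Lipschitz function $\phi$.
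Moreover, for $\eta\in\Lb(X)$,
\begin{equation}\label{eq:ibp}
\int_X\eta\,(\phi-\sH_t\phi)\,d\fm=\int_0^t\!\!\int_X\langle\nabla\eta,\nabla\sH_s\phi\rangle\,d\fm\,ds.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By duality, \eqref{eq:Har} says that $\sH_t\delta_x$ has a density $h$ with respect to $\sH_t\delta_y$
with $\int h^2\,d(\sH_t\delta_y)\le\e^{d^2(x,y)/2t}$.
Apply the Cauchy--Schwarz inequality to $h-1$.

(ii) Put $A=\{\phi>0\}$. By \eqref{eq:Har}, $\sH_t1_A$ vanishes everywhere, so $\fm(A)=\int_X\sH_t1_A\,d\fm=0$.

(iii) For $L,R>0$ put $\zeta_R:=L(R-d(o,\cdot))_+$ and
\begin{equation}\label{eq:trunc}
\phi^R:=\max\{-\zeta_R,\min\{\phi,\zeta_R\}\}\in\Lb(X).
\end{equation}
Then $|\phi^R|\le|\phi|$ and $|\nabla\phi^R|\le\max\{|\nabla\phi|,L\}$,
and $\phi^R=\phi$ on any given ball for large $R$.
This gives the Sobolev-to-Lipschitz property.
The functions $\sH_s\phi^R$ are equi-Lipschitz and converge pointwise to $\sH_s\phi$,
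so their gradients converge weakly in $L^2$ on bounded sets.
Also $\sH_t(|\nabla\phi^R|^2)\to\sH_t(|\nabla\phi|^2)$ boundedly.
Thus \eqref{eq:BE} and \eqref{eq:ibp} pass from $\phi^R$ to $\phi$.
\end{proof}

For $K>0$ we shall need the following result.

\begin{theorem}[{\cite[Theorem~1.1 and Section~5]{GKKO}}]\label{th:GKKO}
Let $X$ be an $\RCD(K,\infty)$-space with $K>0$, and let $u\ne0$ satisfy $\Delta u=-Ku$.
Then $X$ is isomorphic to $(\R,|\cdot|,\e^{-Ks^2/2}ds)\times Y$ for an $\RCD(K,\infty)$-space $Y$,
in such a way that $u$ is a constant multiple of the coordinate $s$.
\end{theorem}

\section{First step: Lift of a horofunction}\label{sc:horo}

Let $(X,d,\fm)$ be an $\RCD(K,\infty)$-space.
We consider limits of distance functions from sets that are far away and not too light.

\begin{definition}[Horofunctions]\label{df:horo}
Let $\alpha\in\R$. A function $b:X\to\R$ is an \emph{$\alpha$-horofunction}
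if there are numbers $T_i\to\infty$ and bounded Borel sets $A_i$ of positive measure such that
\begin{gather}
\ve_i(x):=\sup_{y\in A_i}|d(x,y)-T_i-b(x)|\to0\qquad\text{for every }x\in X,\label{eq:horo1}\\
-\log\fm(A_i)\le\frac{KT_i^2}2+\alpha T_i+o(T_i).\label{eq:horo2}
\end{gather}
\end{definition}

Such a function is $1$-Lipschitz, and $\ve_i$ is $2$-Lipschitz.
Put $\nu_i:=\fm(A_i)^{-1}\fm|_{A_i}$, so that $\Ent_\fm(\nu_i)=-\log\fm(A_i)$.
The lift of $b$ governs the Wasserstein distance from $\nu_i$.

\begin{lemma}[Lift of $b$]\label{lm:lift}
There is $C_0$ such that, for all $i$ and all $\mu\in\cP^2(X)$,
\[
\bigg|W_2^2(\mu,\nu_i)-T_i^2-2T_i\int_Xb\,d\mu\bigg|
\le2|T_i|\int_X\ve_i\,d\mu+\int_X\big(d(o,\cdot)+C_0\big)^2\,d\mu.
\]
For fixed $\mu$, the right-hand side is $o(T_i)$.
\end{lemma}

\begin{proof}
By \eqref{eq:horo1} at $o$, there is $C_0$ with $|d(o,y)-T_i|\le C_0$ on $A_i$ for all $i$.
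For $y\in A_i$ write $d(x,y)=T_i+e(x,y)$.
Then $|e(x,y)|\le d(o,x)+C_0$ and $|e(x,y)-b(x)|\le\ve_i(x)$.
Integrate $d^2=T_i^2+2T_ie+e^2$ against an optimal coupling.
The last claim follows by dominated convergence.
\end{proof}

The next proposition is the semigroup form of $\Delta b\le\alpha-Kb$.
For finite $N$, Laplacian comparison was derived from the convexity of entropy by Gigli \cite{Gi1}.

\begin{proposition}[Laplacian comparison at infinity]\label{pr:comp}
Every $\alpha$-horofunction $b$ satisfies
\[ \e^{Kt}\,\sH_tb(x)\le b(x)+\alpha I_K(t)\qquad\text{for all }x\in X,\ t>0. \]
\end{proposition}

\begin{proof}
Apply \eqref{eq:EVI} with $\mu=\delta_x$ and $\nu=\nu_i$.
Since $\Ent_\fm(\sH_t\delta_x)$ is finite and independent of $i$, Lemma~\ref{lm:lift} and \eqref{eq:horo2} give
\[
\frac{\e^{Kt}-1}2\,T_i^2+T_i\big\{\e^{Kt}\sH_tb(x)-b(x)\big\}
\le I_K(t)\bigg(\frac{KT_i^2}2+\alpha T_i\bigg)+o(T_i).
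\]
The quadratic terms cancel because $KI_K(t)=\e^{Kt}-1$.
Divide by $T_i$ and let $i\to\infty$.
\end{proof}

For the rest of this section let $K=0$.
Without local compactness a pointwise limit of distance functions can be constant.
The entropy bound \eqref{eq:horo2} excludes this.

\begin{proposition}[Unit gradient]\label{pr:unit}
Let $b$ be an $\alpha$-horofunction with $\sH_1b=b+a$ for a constant $a$.
Then $|\nabla b|=1$ a.e.
\end{proposition}

\begin{proof}
We first find $x\ne y$ with $b(x)-b(y)=d(x,y)$.
Let $\mu$ be the normalized restriction of $\fm$ to $B_1(o)$, and put $W_i:=W_2(\mu,\nu_i)=T_i+O(1)$.
Take a geodesic from $\mu$ to $\nu_i$ satisfying \eqref{eq:CD}, and let $\mu_i$ be its point at time $1/W_i$.
Then
\[ W_2(\mu,\mu_i)=1,\qquad W_2(\mu_i,\nu_i)=W_i-1,\qquad\sup_i\Ent_\fm(\mu_i)<\infty, \]
where the last bound comes from \eqref{eq:CD} and \eqref{eq:horo2}.
All transport distances from $\mu$ to $\nu_i$ are $T_i+O(1)$, so $\mu_i$ is concentrated on $B_3(o)$ for large $i$.
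This ball has finite measure, so the densities of $\mu_i$ are uniformly integrable.
Consequently $\int_X\ve_i\,d\mu_i\to0$, and along a subsequence the densities converge weakly in $L^1$
to that of a probability measure $\mu_\infty$.
Lemma~\ref{lm:lift} yields
\[ \int_Xb\,d\mu-\int_Xb\,d\mu_\infty
=\lim_{i\to\infty}\frac{W_i^2-(W_i-1)^2}{2T_i}=1\ge W_2(\mu,\mu_\infty). \]
Since $b$ is $1$-Lipschitz, an optimal coupling of $\mu$ and $\mu_\infty$ is concentrated on pairs with $b(x)-b(y)=d(x,y)$.
It is not concentrated on the diagonal, so the required pair exists.

Suppose now that $|\nabla b|<1$ on a set of positive measure.
By Lemma~\ref{lm:heat}(i), (ii), there are $r>0$ and $L\in(0,1)$ with $\sH_1(|\nabla b|^2)\le L^2$ on $B_r(x)$.
Then $|\nabla b|=|\nabla\sH_1b|\le L$ a.e.\ on $B_r(x)$ by \eqref{eq:BE}.
Moving $y$ along a geodesic towards $x$, we may assume $0<\delta:=d(x,y)\le Lr$.
The function
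\[ v:=\max\big\{0,\min\{b-b(y),\,L(r-d(x,\cdot))\}\big\} \]
has $|\nabla v|\le L$ a.e., so it is $L$-Lipschitz.
But $v(x)=\delta$ and $v(y)=0$, a contradiction.
\end{proof}

\begin{lemma}[Existence and compactness]\label{lm:exist}
\begin{enumerate}[{\rm (i)}]
\item Let $T_i\to\infty$, and let $A_i\subset\{|d(o,\cdot)-T_i|\le C\}$ be Borel sets with $-\log\fm(A_i)\le o(T_i)$.
Along a subsequence there are Borel sets $A_i'\subset A_i$ such that $(A_i',T_i)$ defines a $0$-horofunction.
\item The class of $0$-horofunctions is closed under adding constants,
composing with measure-preserving isometries, and taking pointwise limits.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{x_l\}_{l\in\N}$ be dense in $X$.
All functions involved are $1$-Lipschitz in $x$, so it suffices to check \eqref{eq:horo1} at the points $x_l$.

(i) For each $j$, the map $y\mapsto(d(x_l,y)-T_i)_{l\le j}$ sends $A_i$ into a cube of $\R^j$ that does not depend on $i$.
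Divide this cube into $N_j$ cubes of side at most $1/j$.
Choose $i(j)$ increasing with $T_{i(j)}\ge j\log N_j$.
One of the small cubes has a preimage $A'_{i(j)}\subset A_{i(j)}$ of measure at least $\fm(A_{i(j)})/N_j$,
and these sets satisfy \eqref{eq:horo2} with $\alpha=0$.
Pick $y_j\in A'_{i(j)}$, and pass to a subsequence along which $d(x_l,y_j)-T_{i(j)}$ converges for every $l$.

(ii) The first two claims are clear.
Let $b_j\to b$ pointwise.
From a sequence defining $b_j$, select one pair $(A_j,T_j)$ with $T_j\ge j$ and $-\log\fm(A_j)\le T_j/j$,
for which the error in \eqref{eq:horo1} is at most $1/j$ at $x_1,\dots,x_j$.
These pairs define $b$.
\end{proof}

\section{Second step: Gradient flow of a function with unit gradient}\label{sc:flow}

In this section $X$ is an $\RCD(0,\infty)$-space, $a\in\R$, and $u$ is a Lipschitz function with
\begin{equation}\label{eq:u}
|\nabla u|=1\quad\fm\text{-a.e.},\qquad\sH_tu=u+at\quad\text{for all }t>0.
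\end{equation}
In particular $u$ is $1$-Lipschitz. We write $D\phi:=\langle\nabla u,\nabla\phi\rangle$.

\begin{theorem}[Gradient flow of $u$]\label{th:flow}
There is a group $(F_s)_{s\in\R}$ of isometries of $X$ such that$:$
\begin{enumerate}[{\rm (i)}]
\item $(F_s)_*\fm=\e^{-as}\fm;$
\item $u\circ F_s=u+s$ and $d(x,F_s(x))=|s|$ for all $x;$
\item a Lipschitz function $\phi$ satisfies $D\phi=c$ a.e., for a constant $c$, if and only if $\phi\circ F_s=\phi+cs$ for all $s$.
\end{enumerate}
\end{theorem}

\subsection{The flow on $L^2(X)$}

The function $u$ gives equality in \eqref{eq:BE}.
As in \cite{Gi2,ABS}, the first variation of this equality is a commutation rule.

\begin{lemma}[Properties of $D$]\label{lm:D}
For $\phi,\psi\in W^{1,2}(X)$ and $t>0$,
\[ \int_X(\psi D\phi+\phi D\psi)\,d\fm=-a\int_X\phi\psi\,d\fm,\qquad D\sH_t\phi=\sH_tD\phi. \]
\end{lemma}

\begin{proof}
Since $D:W^{1,2}(X)\to L^2(X)$ is bounded, we may assume $\phi,\psi\in\Lb(X)$.
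The first identity is \eqref{eq:ibp} for the function $u$ with $\eta=\phi\psi$.
Next, \eqref{eq:BE} applied to $u+\ve\phi$ gives
\[ 1+2\ve D\sH_t\phi+\ve^2|\nabla\sH_t\phi|^2\le1+2\ve\sH_tD\phi+\ve^2\sH_t(|\nabla\phi|^2). \]
Let $\ve\to0$ from both sides.
\end{proof}

\begin{lemma}[The group generated by $D$]\label{lm:U}
There is a strongly continuous group $(U_s)_{s\in\R}$ on $L^2(X)$ such that$:$
\begin{enumerate}[{\rm (i)}]
\item $\e^{as/2}U_s$ is an orthogonal map of $L^2(X)$ that preserves $W^{1,2}(X)$ and $\cE;$
\item for $\phi\in W^{1,2}(X)$, we have $\frac d{ds}U_s\phi=DU_s\phi=U_sD\phi$ in $L^2(X);$
\item $U_s(\theta\circ\phi)=\theta\circ U_s\phi$ for $\phi\in L^2(X)$ and Lipschitz $\theta:\R\to\R$ with $\theta(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounded operator $D(1-\Delta)^{-1/2}$ commutes with $\sH_t$, hence with every bounded Borel function of $\Delta$.
Therefore $D$ preserves the range $E_n$ of the spectral projection $1_{[0,n]}(-\Delta)$.
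On $E_n$ it has norm at most $\sqrt n$, and $D+a/2$ is skew-symmetric.
Define $U_s:=\e^{sD}$ on $E_n$.
These definitions are compatible, and $\e^{as/2}U_s$ is orthogonal on $E_n$ and commutes with $\Delta$.
The union of the $E_n$ is dense in $L^2(X)$ and in $W^{1,2}(X)$, so (i) follows by continuous extension.
The identities $U_s\phi-\phi=\int_0^sU_rD\phi\,dr$ and $DU_s\phi=U_sD\phi$ extend in the same way, which gives (ii).

For (iii), let first $\phi\in W^{1,2}(X)$, and let $\theta$ be $C^1$ with bounded derivative.
By the chain rule, $\xi_s:=\theta\circ U_s\phi-U_s(\theta\circ\phi)$ lies in $W^{1,2}(X)$
and is differentiable in $L^2(X)$ with derivative $D\xi_s$.
Lemma~\ref{lm:D} gives $\frac d{ds}\|\xi_s\|_{L^2}^2=-a\|\xi_s\|_{L^2}^2$.
Since $\xi_0=0$, we get $\xi_s=0$.
The general case follows by approximating $\phi$ and $\theta$.
\end{proof}

\subsection{Behavior of the distance under the flow}

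\begin{proof}[Proof of Theorem~$\ref{th:flow}$]
Apply Lemma~\ref{lm:U}(iii) with $\theta(r)=\min\{r^2,1\}$ and with $\theta(r)=|r|$.
We see that $U_s$ maps indicator functions of sets of finite measure to indicator functions,
and that it preserves the lattice operations.
So $U_s$ induces an automorphism of the measure algebra of $\fm$, which multiplies measures by $\e^{-as}$.
By von Neumann's point realization theorem (see \cite[\S9.5]{Bo}),
there are Borel maps $F_s$ with $U_s\phi=\phi\circ F_s$.
They satisfy (i), and $F_s\circ F_r=F_{s+r}$ a.e.

For $\phi,\psi\in W^{1,2}(X)\cap L^\infty(X)$ we have
$\int_X\psi|\nabla\phi|^2\,d\fm=\cE(\phi,\phi\psi)-\frac12\cE(\phi^2,\psi)$.
Together with Lemma~\ref{lm:U}(i), this shows that
\[ \int_X(\psi\circ F_s)\,|\nabla(\phi\circ F_s)|^2\,d\fm
=\e^{-as}\int_X\psi|\nabla\phi|^2\,d\fm
=\int_X(\psi|\nabla\phi|^2)\circ F_s\,d\fm. \]
Hence $|\nabla(\phi\circ F_s)|=|\nabla\phi|\circ F_s$ a.e.

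We return to points as in \cite[Section~4]{GKKO}.
Let $\Phi$ be the countable family of functions $(R-d(x_l,\cdot))_+$, where $R\in\N$ and $\{x_l\}$ is dense.
Then $d(x,y)=\sup_{\phi\in\Phi}|\phi(x)-\phi(y)|$.
By the Sobolev-to-Lipschitz property, there is a set of full measure on which all the functions $\phi\circ F_s$, $\phi\in\Phi$, are $1$-Lipschitz.
So $F_s$ is $1$-Lipschitz on this dense set, and we replace it by its continuous extension.
The group law now holds everywhere, so each $F_s$ is an isometry.

By Lemma~\ref{lm:U}(ii), for $\phi\in\Lb(X)$,
\begin{equation}\label{eq:ode}
\phi\circ F_s-\phi=\int_0^s(D\phi)\circ F_r\,dr.
\end{equation}
Thus $|\phi\circ F_s-\phi|\le|s|\Lip\phi$ a.e., and everywhere by continuity.
Taking $\phi\in\Phi$ gives $d(x,F_s(x))\le|s|$.
Using this bound and the truncations \eqref{eq:trunc}, we see that \eqref{eq:ode} holds in $L^2$ of every ball for every Lipschitz $\phi$.
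This gives one implication in (iii), and the other follows by differentiating at $s=0$.
Finally (iii) with $\phi=u$ gives $u\circ F_s=u+s$, and then $d(x,F_s(x))\ge|s|$.
\end{proof}

\section{Third step: Isometric splitting}\label{sc:isom}

We keep the assumption \eqref{eq:u}. Put $Y:=u^{-1}(0)$ and $\pi(x):=F_{-u(x)}(x)\in Y$.

\begin{proposition}[Pythagorean identity]\label{pr:pyth}
For all $x,y\in X$,
\[ d^2(x,y)=|u(x)-u(y)|^2+d^2\big(\pi(x),\pi(y)\big). \]
\end{proposition}

\begin{proof}
Fix $y$, and put $v:=u-u(y)$ and $\rho(x):=\inf_sd(F_s(x),y)$.
We shall prove $d^2(\cdot,y)=v^2+\rho^2$.
This suffices, since $\inf_sd(F_s(x),y)$ is unchanged when $x$ and $y$ are replaced by $\pi(x)$ and $\pi(y)$.
By Theorem~\ref{th:flow}(iii), every Lipschitz function $g$ that is invariant under the flow satisfies
\begin{equation}\label{eq:orth}
|\nabla(g+cv)|^2=|\nabla g|^2+c^2\qquad\text{a.e., for }c\in\R.
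\end{equation}
For $|c|<1$ write $\bar c:=\sqrt{1-c^2}$.

The function $\rho$ is $1$-Lipschitz and invariant.
By \eqref{eq:orth} and the Sobolev-to-Lipschitz property, $\bar c\rho+cv$ is $1$-Lipschitz.
It vanishes at $y$, so taking the supremum over $c$ gives
\begin{equation}\label{eq:lower}
d^2(\cdot,y)\ge v^2+\rho^2.
\end{equation}

For the converse, consider the invariant function
\[ g_c(x):=\inf_{s\in\R}\big\{d(F_s(x),y)-c\,v(F_s(x))\big\}\ge0. \]
The infimum is attained, because $d(F_s(x),y)\ge|v(x)+s|$ and $|c|<1$.
The function $g_c(x)+cv(x)=\inf_s\{d(F_s(x),y)-cs\}$ is an infimum of $1$-Lipschitz functions, so it is $1$-Lipschitz.
By \eqref{eq:orth}, $g_c$ is $\bar c$-Lipschitz.
Since $g_c(y)=0$, invariance gives $g_c\le\bar c\rho$.

Now fix $x$.
If $\rho(x)=0$, then $x$ lies on the orbit of $y$, and $d(x,y)=|v(x)|$.
Otherwise choose $c:=v(x)/\sqrt{v(x)^2+\rho(x)^2}$.
Let $s$ attain the infimum in $g_c(x)$, and put $w:=v(x)+s$.
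By \eqref{eq:lower},
\[ \sqrt{w^2+\rho(x)^2}\le d(F_s(x),y)=g_c(x)+cw\le\bar c\rho(x)+cw\le\sqrt{w^2+\rho(x)^2}. \]
So equality holds throughout.
Equality in the last step makes $(w,\rho(x))$ parallel to $(c,\bar c)$.
Hence $w=v(x)$ and $s=0$, and the first equality is the claim.
\end{proof}

The following lemma is proved as in \cite{Gi2} and \cite[Section~5]{GKKO}. We recall the argument.

\begin{lemma}[The factor is $\RCD$]\label{lm:factor}
Let $X=\R^k\times Y$ be an $\RCD(0,\infty)$-space with $\fm=\e^{\langle a,v\rangle}dv\times\fm_Y$ for some $a\in\R^k$.
Then $Y$ is an $\RCD(0,\infty)$-space.
\end{lemma}

\begin{proof}
As a factor of $X$, the space $Y$ is complete, separable and geodesic.
Let $\lambda$ be the normalized restriction of $\e^{\langle a,v\rangle}dv$ to $[0,1]^k$.
For $\mu_0,\mu_1\in\cP^2(Y)$ of finite entropy, join $\lambda\times\mu_0$ and $\lambda\times\mu_1$ by a geodesic $(\eta_s)$ satisfying \eqref{eq:CD}.
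Its length is $W_2(\mu_0,\mu_1)$.
On a product, $W_2^2$ is at least the sum of the squared distances between the marginals.
So the first marginal of $\eta_s$ is $\lambda$, and the second marginals $\mu_s$ form a geodesic.
Jensen's inequality gives $\Ent_\fm(\eta_s)\ge\Ent_{\fm_Y}(\mu_s)+c$ for a constant $c$, with equality at $s=0,1$.
Hence $Y$ satisfies $\CD(0,\infty)$.

Let $g\in\Lb(Y)$ and let $\pi:X\to Y$ be the projection.
We have $|\nabla(g\circ\pi)|\le|\nabla g|\circ\pi$ by relaxation, since composition with $\pi$ preserves slopes.
Conversely, $|\nabla(g\circ\pi)|$ is translation invariant, so it equals $h\circ\pi$ a.e.\ for some function $h$ on $Y$.
A test plan on $Y$, placed at a constant height with law $\lambda$, is a test plan on $X$.
So $h$ is a weak upper gradient of $g$, and $|\nabla(g\circ\pi)|=|\nabla g|\circ\pi$.
Therefore the parallelogram law holds on $\Lb(Y)$.
By density in energy and lower semicontinuity, one inequality in this law holds on all of $W^{1,2}(Y)$.
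Applying it to the sum and the difference of two functions gives the other.
\end{proof}

\begin{theorem}[Isometric splitting]\label{th:func}
Under \eqref{eq:u}, the map $(u,\pi):X\to\R\times Y$ is an isometry.
It sends $\fm$ to $\e^{at}dt\times\fm_Y$ for a measure $\fm_Y$, and $(Y,d,\fm_Y)$ is an $\RCD(0,\infty)$-space.
\end{theorem}

\begin{proof}
The map is onto, since it turns $F_s$ into translation by $s$.
It is isometric by Proposition~\ref{pr:pyth}.
By Theorem~\ref{th:flow}, the measure $\e^{-au}\fm$ is translation invariant.
It is finite on bounded sets, so it equals $dt\times\fm_Y$ for some $\fm_Y$.
Now apply Lemma~\ref{lm:factor}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:line}$]
Let $b^\pm(x):=\lim_{T\to\infty}\{d(x,\gamma^\pm(T))-T\}$ and $\alpha^\pm:=\alpha(\gamma^\pm)$.
Let $\alpha$ be a real number with $\alpha\ge\alpha^+$.
By \eqref{eq:alpha} there are $T_i\ge i$ such that the balls $A_i=B_{1/i}(\gamma^+(T_i))$ satisfy \eqref{eq:horo2}.
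So $b^+$ is an $\alpha$-horofunction.
Since $\sH_tb^+$ is finite, Proposition~\ref{pr:comp} shows that $\alpha^+>-\infty$.
The same applies to $b^-$, and we may assume that both $\alpha^\pm$ are finite.

The function $w:=b^++b^-$ is nonnegative and vanishes at $\gamma(0)$. Therefore
\begin{equation}\label{eq:excess}
0\le\e^{Kt}\,\sH_tw(\gamma(0))\le(\alpha^++\alpha^-)I_K(t).
\end{equation}
This proves $\alpha^++\alpha^-\ge0$.

Assume that the sum is zero. Then $w\equiv0$ by Lemma~\ref{lm:heat}(ii).
The inequalities of Proposition~\ref{pr:comp} for $b^+$ and $b^-$ are now opposite to each other.
With $a:=\alpha^-$ we get
\[ \e^{Kt}\sH_tb^-=b^-+aI_K(t). \]
If $K=0$, then $u:=b^-$ satisfies \eqref{eq:u} by Proposition~\ref{pr:unit}, and Theorem~\ref{th:func} applies.
If $K>0$, then $u:=b^--a/K$ lies in $L^2(X)$ and satisfies $\sH_tu=\e^{-Kt}u$, so Theorem~\ref{th:GKKO} applies.
Here $\Lip u=1$, so $u$ is the coordinate $s$ up to sign.
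In both cases $X=\R\times Y$ with $b^-$ as first coordinate, and the measure is as in (ii).
Since $b^-(\gamma(t))=t$ and $\gamma$ has unit speed, the $Y$-component of $\gamma$ is constant.

Conversely, assume (i) and (ii).
The ball $B_r(\gamma(T))$ lies between $(T-r/2,T+r/2)\times B_{r/2}(y_0)$ and $(T-r,T+r)\times B_r(y_0)$.
So the lower limit in \eqref{eq:alpha} for $\gamma^\pm$ is within $Kr$ of $\mp a$.
Hence $\alpha^\pm=\mp a$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:ends}$]
Let $X\setminus C=E^+\sqcup E^-$ with $C$ compact and $E^\pm$ open of infinite measure.
For each sign there are infinitely many $T\in\N$ with $\fm(E^\pm\cap\{T\le d(o,\cdot)<T+1\})\ge T^{-2}$.
Lemma~\ref{lm:exist}(i) gives $0$-horofunctions $b^\pm$ defined by subsets of $E^\pm$. Put $w:=b^++b^-$.

Let $x\in E^+$. Geodesics from $x$ to the sets defining $b^-$ meet $C$.
By compactness there is $z\in C$ with $b^-(x)=d(x,z)+b^-(z)$.
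Since $b^+$ is $1$-Lipschitz, $w(x)\ge w(z)$.
The same holds for $x\in E^-$, so $w$ attains its minimum at a point of $C$.
As $\sH_tw\le w$, Lemma~\ref{lm:heat}(ii) shows that $w$ is constant.
Hence $\sH_tb^+=b^+$.
Proposition~\ref{pr:unit} and Theorem~\ref{th:func} give $X=\R\times Y$ with $a=0$.

Choose $R$ with $C\subset Q:=[-R,R]\times\pi(C)$.
If $\pi(C)\ne Y$, then $X\setminus Q$ is connected.
One of the sets $E^\pm$ is then contained in the bounded set $Q$, which is impossible.
So $Y=\pi(C)$ is compact.
\end{proof}

\section{Final step and some remarks}\label{sc:final}

Let $X$ be an $\RCD(0,\infty)$-space.
Denote by $\cA$ the set of Lipschitz functions $u$ such that $|\nabla u|$ is a.e.\ constant and $\sH_tu=u$ for all $t$.

\begin{lemma}[Euclidean factor]\label{lm:eucl}
$X$ is isomorphic to $(\R^k,|\cdot|,\cL^k)\times Y$ for some $k\ge0$ and an $\RCD(0,\infty)$-space $Y$,
in such a way that $\cA$ consists of the affine functions of the $\R^k$-coordinate.
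Every measure-preserving isometry of $X$ is a product of isometries of $\R^k$ and of $Y$.
\end{lemma}

\begin{proof}
Let $u,v\in\cA$. By \eqref{eq:BE} we have $|\nabla(u\pm v)|^2\le\sH_t(|\nabla(u\pm v)|^2)$.
The sum of the two functions $|\nabla(u\pm v)|^2$ is constant, so both inequalities are equalities.
By Lemma~\ref{lm:heat}(i), both functions are constant.
Hence $\cA$ is a vector space, and $\langle\nabla u,\nabla v\rangle$ defines an inner product on $\cA$ modulo constants.

Let $u_1,\dots,u_k\in\cA$ be orthonormal, with flows $F^1,\dots,F^k$.
By Theorem~\ref{th:flow}(iii), $F^i$ preserves $u_j$ for $j\ne i$.
Apply Proposition~\ref{pr:pyth} to $u_1$, then to $u_2$ on $\{u_1=0\}$, and so on.
We obtain an isometry $X\cong\R^k\times Y$ whose first component is $U:=(u_1,\dots,u_k)$.
The point $F^i_s(x)$ is at distance $|s|$ from $x$ and its $i$-th coordinate is larger by $s$.
So $F^i_s$ is a translation.
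Thus $\fm$ is translation invariant, $\fm=\cL^k\times\fm_Y$, and Lemma~\ref{lm:factor} applies.

Comparing the slices of two concentric balls gives $\fm(B_2(o))\ge2^k\fm(B_1(o))$.
So $k$ is bounded, and we may take the family $u_1,\dots,u_k$ maximal.
Then $\cA$ is spanned by this family and the constants.

A measure-preserving isometry $g$ preserves $\cA$ and its inner product.
Hence $U\circ g=g_1\circ U$ for an isometry $g_1$ of $\R^k$.
Then $g$ preserves $d^2(x,x')-|U(x)-U(x')|^2$, which is the squared distance between the $Y$-components.
So $g$ is a product map.
\end{proof}

From now on $G$ is as in Theorem~\ref{th:structure}, and $o=(0,y_0)$.
We need the following averaging device in case (b).
The group $G$ is then countable.
The function $N:=\sum_g1_\Omega\circ g\ge1$ is finite a.e.,
since properness gives $\int_BN\,d\fm=\sum_g\fm(\Omega\cap gB)\le C_B\,\fm(\Omega)$ for bounded $B$.
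Thus $\chi:=1_\Omega/N$ satisfies
\[ \sum_{g\in G}\chi\circ g=1\quad\text{a.e.},\qquad V:=\int_X\chi\,d\fm<\infty. \]
If $q\ge0$ is a function on $X\times X$ invariant under the diagonal action,
then inserting this sum and changing variables gives the \emph{mass transport identity}
\begin{equation}\label{eq:mtp}
\iint q(x,y)\chi(x)\,\fm(dx)\fm(dy)=\iint q(x,y)\chi(y)\,\fm(dx)\fm(dy).
\end{equation}

The main point is the next proposition.
In case (a) we use a pair of opposite horofunctions, in the spirit of \cite{CG1}.
In case (b) we use the heat kernel to build almost invariant functions, as is done for random walks in \cite{KV}.
Compare also the use of horofunctions for Brownian motion in \cite{KL}.

\begin{proposition}[Bounded orbits]\label{pr:orbit}
The orbits of $G$ in $Y$ are bounded.
\end{proposition}

\begin{proof}
Suppose not.
Let $\cB$ be the class of $0$-horofunctions on $X$ that depend only on the $Y$-coordinate.
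By Lemmas~\ref{lm:exist}(ii) and \ref{lm:eucl}, it is closed under adding constants, composing with elements of $G$, and pointwise limits.
A horofunction defined by subsets of balls $B_C((0,y_i))$, with $C$ fixed and $d_Y(y_0,y_i)\to\infty$,
depends only on the $Y$-coordinate, by the form of the product metric.
For $b\in\cB$, Proposition~\ref{pr:comp} gives $\sigma_b:=b-\sH_1b\ge0$. Put $\tau_b:=\min\{\sigma_b,1\}$.

We claim that there are $b\in\cB$ and $R>0$ with
\begin{equation}\label{eq:claim}
\inf\big\{\sH_1\tau_b(x)\,\big|\,x\in G\cdot B_R(o)\big\}=0.
\end{equation}

\emph{Case} (a).
Choose $R$ with $G\cdot B_R(o)=X$. Then every ball of radius $R+1$ has measure at least $\fm(B_1(o))$.
Take $y_i^\pm\in Y$ at distance $2T_i\to\infty$ from each other.
After applying an element of $G$, we may assume that they have a midpoint in $B_R(y_0)$.
Apply Lemma~\ref{lm:exist}(i) to the balls $B_{R+1}((0,y_i^+))$,
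and then along the resulting subsequence to $B_{R+1}((0,y_i^-))$.
We obtain $b^\pm\in\cB$, and the triangle inequality gives $w:=b^++b^-\ge-2(R+1)$.
The function $t\mapsto\sH_tw(o)$ is nonincreasing and bounded below, so
\[ 0\le\sH_t\tau_{b^+}(o)\le\sH_t(w-\sH_1w)(o)=\sH_tw(o)-\sH_{t+1}w(o)\to0 \]
as $t\to\infty$.
Since $\sH_t\tau_{b^+}(o)$ is an average of $\sH_1\tau_{b^+}$ for $t>1$, we get \eqref{eq:claim} for $b=b^+$.

\emph{Case} (b).
Take $g_i\in G$ with $d_Y(y_0,g_iy_0)\to\infty$.
The balls $B_1((0,g_iy_0))$ all have the same measure, so Lemma~\ref{lm:exist}(i) gives some $b\in\cB$.
The functions $\sH_sb$ are $1$-Lipschitz.
So \eqref{eq:ibp} with $\eta=\xi^2$ gives
\begin{equation}\label{eq:flux}
\int_X\xi^2\sigma_b\,d\fm\le2\|\xi\|_{L^2}\,\cE(\xi,\xi)^{1/2}
\end{equation}
for $\xi\in\Lb(X)$. By density and Fatou's lemma this holds for all $\xi\in W^{1,2}(X)$.

Put $\psi_t:=\sqrt{\sH_t\chi}$, so that $\|\psi_t\|_{L^2}^2=V$, and let
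$\delta_t:=\int_X\psi_t(\psi_t-\sH_1\psi_t)\,d\fm$.
We use $(\sqrt r-\sqrt s)^2\le|r-s|$, and then \eqref{eq:mtp} in the variables $(x,z)$:
\begin{align*}
2\delta_t&=\iint\big(\psi_t(x)-\psi_t(y)\big)^2p_1(x,y)\,\fm(dx)\fm(dy)\\
&\le\iiint|p_t(x,z)-p_t(y,z)|\,p_1(x,y)\,\chi(z)\,\fm(dx)\fm(dy)\fm(dz)\\
&=\iint\|p_t(x,\cdot)-p_t(y,\cdot)\|_{L^1}\,p_1(x,y)\,\chi(x)\,\fm(dx)\fm(dy).
\end{align*}
The measure $p_1(x,y)\chi(x)\,\fm(dx)\fm(dy)$ is finite.
So $\delta_t\to0$ as $t\to\infty$, by Lemma~\ref{lm:heat}(i) and dominated convergence.

For $\lambda\ge0$, both $(1-\e^{-\lambda})^2$ and $\lambda\e^{-2\lambda}$ are at most $1-\e^{-\lambda}$.
By the spectral theorem, $\xi_t:=\sH_1\psi_t$ therefore satisfies
$\|\psi_t-\xi_t\|_{L^2}^2\le\delta_t$ and $\cE(\xi_t,\xi_t)\le\delta_t$.
For $t>1$, \eqref{eq:flux} now gives
\[ \int_X\sH_{t-1}\chi\cdot\sH_1\tau_b\,d\fm=\int_X\psi_t^2\tau_b\,d\fm
\le2\int_X\xi_t^2\sigma_b\,d\fm+2\delta_t\le4\sqrt{V\delta_t}+2\delta_t\to0. \]
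On the other hand, let $S:=G\cdot B_1(o)$.
Applying \eqref{eq:mtp} to $q(x,y)=1_S(x)p_{t-1}(x,y)$ gives
\[ \int_S\sH_{t-1}\chi\,d\fm=\int_S\chi\,d\fm>0, \]
and the right-hand side does not depend on $t$.
This proves \eqref{eq:claim} with $R=1$.

\emph{Conclusion.}
By \eqref{eq:claim} there are $g_j\in G$ and $z_j\in B_R(o)$ with $\sH_1\tau_b(g_jz_j)\to0$.
Put $b_j:=b\circ g_j-b(g_jo)\in\cB$, so that $\tau_{b_j}=\tau_b\circ g_j$.
Since $0\le\tau_{b_j}\le1$, the Harnack inequality \eqref{eq:Har} gives
\[ \big(\sH_1\tau_{b_j}(o)\big)^2\le\e^{R^2/2}\,\sH_1\tau_{b_j}(z_j)\to0. \]
The $b_j$ are $1$-Lipschitz and vanish at $o$.
As $X$ is separable, a subsequence converges pointwise to some $u\in\cB$.
By dominated convergence, $\tau_{b_j}\to\tau_u$ pointwise and $\sH_1\tau_u(o)=0$.
Lemma~\ref{lm:heat}(ii) and continuity give $\sH_1u=u$.
Since $t\mapsto\sH_tu$ is nonincreasing, $\sH_tu=u$ for all $t$.
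By Proposition~\ref{pr:unit}, $|\nabla u|=1$ a.e.
So $u$ is a nonconstant element of $\cA$ that depends only on the $Y$-coordinate.
This contradicts Lemma~\ref{lm:eucl}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:structure}$]
We use the splitting of Lemma~\ref{lm:eucl}.
In case (a), $Y$ lies within bounded distance of one orbit.
By Proposition~\ref{pr:orbit} it is bounded, and so it has finite measure.
If the action is cocompact, then $\inf_x\fm(B_r(x))>0$ for every $r>0$.
Bounded sets are then totally bounded, and $Y$ is compact.

In case (b), Proposition~\ref{pr:orbit} shows that the action of $G$ on $\R^k$ is proper.
So it has finite kernel and discrete image.
Using a Dirichlet domain, choose a Borel function $\theta\ge0$ on $\R^k$ with $\sum_g\theta\circ g=1$. Then
\[ \fm_Y(Y)\int_{\R^k}\theta\,d\cL^k
=\sum_{g\in G}\int_X(\theta\circ U)(\chi\circ g)\,d\fm
=\sum_{g\in G}\int_X(\theta\circ g^{-1}\circ U)\,\chi\,d\fm=V<\infty. \]
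Both factors on the left are positive.
Hence $\fm_Y(Y)<\infty$, and the image of $G$ has finite covolume in $\R^k$.
By Bieberbach's theorems (see \cite[Chapter~3]{Wo}), the image is crystallographic and contains $\Z^k$ with finite index.
An extension of $\Z^k$ by a finite normal subgroup again contains $\Z^k$ with finite index.
\end{proof}

We finish with some remarks on the hypotheses.

\begin{remark}
(a) The condition in Theorem~\ref{th:line} cannot be relaxed to smallness of $\alpha(\gamma^+)+\alpha(\gamma^-)$.
On $\R\times S^1$ take the metric $dr^2+\varphi(r)^2d\vartheta^2$ with $\varphi=2+\tanh r$,
and a potential $f(r)$ with $f'=4+2\tanh r$.
The eigenvalues of $\Ric_f$ are $f''-\varphi''/\varphi$ and $(f'\varphi'-\varphi'')/\varphi$.
They are nonnegative, because $|\varphi''|\le2\varphi'=f''$, $\varphi\ge1$ and $f'\ge2$.
The meridians are lines with $\alpha(\gamma^+)=6$ and $\alpha(\gamma^-)=-2$.
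The surface is not flat, so it does not split.
Rescaling the metric makes the sum of the decay rates arbitrarily small.

(b) In the same example exactly one end has infinite measure.
So both sets in Theorem~\ref{th:ends} must be assumed to have infinite measure.

(c) In Theorem~\ref{th:structure} the group must preserve the measure.
Hyperbolic space with the weight from the introduction has a transitive isometry group and does not split.
Finite covolume cannot be dropped from case (b) either:
Wei \cite{We} realized every finitely generated torsion-free nilpotent group as the fundamental group of a complete manifold with $\Ric>0$.

(d) Inequality \eqref{eq:excess} bounds an average of the excess $b^++b^-$ by the sum of the decay rates.
It may serve as a dimension-free substitute for the Abresch--Gromoll inequality in an almost splitting theorem.
We have not pursued this.
\end{remark}

{\small
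\begin{thebibliography}{GKKO}

\bibitem[ABS]{ABS}
L.~Ambrosio, E.~Bru\`e and D.~Semola,
Rigidity of the 1-Bakry--\'Emery inequality and sets of finite perimeter in RCD spaces.
Geom.\ Funct.\ Anal.\ {\bf 29} (2019), 949--1001.

\bibitem[AGMR]{AGMR}
L.~Ambrosio, N.~Gigli, A.~Mondino and T.~Rajala,
Riemannian Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite measure.
Trans.\ Amer.\ Math.\ Soc.\ {\bf 367} (2015), 4661--4701.

\bibitem[AGS1]{AGS1}
L.~Ambrosio, N.~Gigli and G.~Savar\'e,
Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below.
Invent.\ Math.\ {\bf 195} (2014), 289--391.

\bibitem[AGS2]{AGS2}
L.~Ambrosio, N.~Gigli and G.~Savar\'e,
Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces.
Rev.\ Mat.\ Iberoam.\ {\bf 29} (2013), 969--996.

\bibitem[AGS3]{AGS3}
L.~Ambrosio, N.~Gigli and G.~Savar\'e,
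Metric measure spaces with Riemannian Ricci curvature bounded from below.
Duke Math.\ J.\ {\bf 163} (2014), 1405--1490.

\bibitem[Bo]{Bo}
V.~I.~Bogachev, Measure theory, Vol.~II. Springer, Berlin, 2007.

\bibitem[CC]{CC}
J.~Cheeger and T.~H.~Colding,
Lower bounds on Ricci curvature and the almost rigidity of warped products.
Ann.\ of Math.\ {\bf 144} (1996), 189--237.

\bibitem[CG1]{CG1}
J.~Cheeger and D.~Gromoll,
The splitting theorem for manifolds of nonnegative Ricci curvature.
J.\ Differential Geom.\ {\bf 6} (1971/72), 119--128.

\bibitem[CG2]{CG2}
J.~Cheeger and D.~Gromoll,
On the structure of complete manifolds of nonnegative curvature.
Ann.\ of Math.\ {\bf 96} (1972), 413--443.

\bibitem[CMS]{CMS}
A.~Cucinotta, M.~Magnabosco and D.~Semola,
New topological restrictions for spaces with nonnegative Ricci curvature.
Preprint (2026). {\sf arXiv:2601.14231}

\bibitem[FLZ]{FLZ}
F.~Fang, X.-D.~Li and Z.~Zhang,
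Two generalizations of Cheeger--Gromoll splitting theorem via Bakry--\'Emery Ricci curvature.
Ann.\ Inst.\ Fourier {\bf 59} (2009), 563--573.

\bibitem[Gi1]{Gi1}
N.~Gigli, On the differential structure of metric measure spaces and applications.
Mem.\ Amer.\ Math.\ Soc.\ {\bf 236} (2015).

\bibitem[Gi2]{Gi2}
N.~Gigli, The splitting theorem in non-smooth context. {\sf arXiv:1302.5555}

\bibitem[GKKO]{GKKO}
N.~Gigli, C.~Ketterer, K.~Kuwada and S.~Ohta,
Rigidity for the spectral gap on $\RCD(K,\infty)$-spaces.
Amer.\ J.\ Math.\ {\bf 142} (2020), 1559--1594.

\bibitem[Ha]{Ha}
B.-X.~Han,
Sharp and rigid isoperimetric inequality in metric measure spaces with non-negative Ricci curvature.
Preprint (2022). {\sf arXiv:2212.11570}

\bibitem[KV]{KV}
V.~A.~Kaimanovich and A.~M.~Vershik,
Random walks on discrete groups: boundary and entropy.
Ann.\ Probab.\ {\bf 11} (1983), 457--490.

\bibitem[KL]{KL}
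A.~Karlsson and F.~Ledrappier,
Propri\'et\'e de Liouville et vitesse de fuite du mouvement brownien.
C.\ R.\ Math.\ Acad.\ Sci.\ Paris {\bf 344} (2007), 685--690.

\bibitem[Li]{Li}
H.~Li, Dimension-free Harnack inequalities on $\RCD(K,\infty)$ spaces.
J.\ Theoret.\ Probab.\ {\bf 29} (2016), 1280--1297.

\bibitem[Lic]{Lic}
A.~Lichnerowicz, Vari\'et\'es riemanniennes \`a tenseur C non n\'egatif.
C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ A-B {\bf 271} (1970), A650--A653.

\bibitem[Lis]{Lis}
S.~Lisini, Characterization of absolutely continuous curves in Wasserstein spaces.
Calc.\ Var.\ Partial Differential Equations {\bf 28} (2007), 85--120.

\bibitem[MW]{MW}
A.~Mondino and G.~Wei,
On the universal cover and the fundamental group of an $\RCD^*(K,N)$-space.
J.\ Reine Angew.\ Math.\ {\bf 753} (2019), 211--237.

\bibitem[St]{St}
K.-T.~Sturm, On the geometry of metric measure spaces.~I.
Acta Math.\ {\bf 196} (2006), 65--131.

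\bibitem[Wa]{Wa}
F.-Y.~Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds.
Probab.\ Theory Related Fields {\bf 109} (1997), 417--424.

\bibitem[We]{We}
G.~Wei, Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups.
Bull.\ Amer.\ Math.\ Soc.\ {\bf 19} (1988), 311--313.

\bibitem[WW]{WW}
G.~Wei and W.~Wylie, Comparison geometry for the Bakry--Emery Ricci tensor.
J.\ Differential Geom.\ {\bf 83} (2009), 377--405. Numbering as in {\sf arXiv:0706.1120}.

\bibitem[Wo]{Wo}
J.~A.~Wolf, Spaces of constant curvature. Sixth edition. AMS Chelsea, Providence, 2011.

\bibitem[Wy]{Wy}
W.~Wylie, A warped product version of the Cheeger--Gromoll splitting theorem.
Trans.\ Amer.\ Math.\ Soc.\ {\bf 369} (2017), 6661--6681.

\end{thebibliography}
}
\end{document}
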